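\documentclass[12pt]{amsart}
\usepackage{amssymb}

\begin{document}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title{Densities of noncommutative polynomials}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a nonconstant self-adjoint polynomial in variables of finite free Fisher information has a density, and we find the optimal H\"older exponent of its distribution function. A density also exists for any self-adjoint polynomial in free nonatomic variables which involves at least two of them. For free variables with arbitrary atoms, we show that matrix polynomials create no singular continuous part. The proofs combine a twist by roots of unity with a Sard type theorem.
\end{abstract}

\maketitle

\section*{Introduction}

The subject of this paper is the regularity of polynomials in noncommuting random variables. Given bounded self-adjoint variables $x_1,\ldots,x_n$ and a self-adjoint polynomial $p$, the problem is to decide whether the following measure has a density:
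$$\mu={\rm law}\,(p(x_1,\ldots,x_n))$$

For commuting variables with a joint density this is elementary. In free probability \cite{vdn} there are two natural hypotheses: freeness, or finiteness of Voiculescu's free Fisher information \cite{vo}.

For sums and products of free variables the answer is known. Belinschi \cite{be} proved that the free additive convolution of two measures, none of them a Dirac mass, has no singular continuous part. The multiplicative case on the positive half-line is treated by Ji \cite{ji}.

For general polynomials, the atoms are well understood. There are none if the variables are free and nonatomic, by Shlyakhtenko and Skoufranis \cite{ss}, or if the Fisher information is finite, by Charlesworth and Shlyakhtenko \cite{cs} and Mai, Speicher and Weber \cite{msw}. For free variables with atoms, see \cite{acsy}.

Much less is known about the continuous part. It has a density when the Cauchy transform is algebraic, for instance for semicircular variables \cite{ss}, \cite{an}. Under assumptions which include a dual system, $\mu$ is not singular \cite{cs}. Under finite Fisher information, Banna and Mai \cite{bm} proved that the distribution function is H\"older continuous, with exponent $2/(3(2^d-1))$ in degree $d$. To our knowledge the existence of a density has remained open, under either of the two hypotheses.

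We prove here the following results, for $p$ nonconstant.
\begin{enumerate}
\item Fisher information. If this is finite, then $\mu$ has a density. The density is locally in $L^3$ outside a finite set, which depends only on $p$.

\item H\"older exponent. Under the same assumption the distribution function has exponent $2/(3d)$, and with a dual system it has exponent $1/d$. Both values are optimal.

\item Free variables. If none of the $x_j$ has a singular continuous part, then no self-adjoint matrix polynomial in them has one. The atoms of the $x_j$ can be arbitrary.

\item Free nonatomic variables. If $p$ involves at least two of them, then $\mu$ has a density, even when all the $x_j$ are singular.
\end{enumerate}

The method uses a twist by roots of unity, which resembles one in the work of Banica, Belinschi, Capitaine and Collins on free Bessel laws \cite{bbcc}. These authors weight $s$ free Poisson variables, or the $s$ blocks of a matrix, by the powers of $w=e^{2\pi i/s}$. Summing over the roots of unity then removes all the terms whose indices do not match. We apply our twist to the spectral projections $e_1,\ldots,e_s$ of $p$ on $s$ short intervals:
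$$U=\sum_{k=1}^sw^ke_k$$

Averaging over the powers of $U$ turns one global commutator bound into an estimate for all the intervals together. This estimate forces a certain gradient to vanish on the singular part of $\mu$. That part is therefore carried by the critical values of a function on a finite dimensional space. Similarly, in \cite{bbcc} the edges of the support are found as critical values.

The other ingredients are as follows. The commutator bounds are due to Voiculescu \cite{vo} and Dabrowski \cite{da}. Lowering the degree by a difference quotient is the method of \cite{cs}, \cite{msw}, \cite{bm}. The reduction to finite dimensions is a standard device of free real algebraic geometry \cite{hm}. The role of the critical values is familiar from Mourre's theory \cite{mo}. For (4) we also need the free Bertini theorem of Vol\v{c}i\v{c} \cite{vl}.

The paper has four parts:
\begin{enumerate}
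\item Sections 1-3 contain the tools: commutators, critical values, and the twisting estimate.

\item Sections 4-5 deal with finite Fisher information.

\item Sections 6-8 deal with free variables.

\item Section 9 shows that the results are sharp.
\end{enumerate}

\section*{0. Notations}

The self-adjoint operators $x_1,\ldots,x_n$ generate a von Neumann algebra $M$, with a faithful normal tracial state $\tau$. The law of $x_j$ is denoted $\mu_j$.
\begin{enumerate}
\item $\mathcal R=\mathbb C\langle X_1,\ldots,X_n\rangle$ is the free algebra, with $X_j^*=X_j$. A polynomial which multiplies an element of $L^2(M)$, or stands under $\tau$ or $\|\cdot\|$, is evaluated at $x$.

\item The free difference quotient $\partial_j:\mathcal R\to\mathcal R\otimes\mathcal R$ sends a monomial to the sum of the $a\otimes b$, over all the ways of writing it as $aX_jb$. For any $q\in\mathcal R$ we write $\partial_jq=\sum a\otimes b$.

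\item The law $\mu$ of a self-adjoint $P\in M_N(\mathcal R)$ is the spectral measure of $P(x)$ with respect to ${\rm tr}\otimes\tau$, where ${\rm tr}$ is the normalized trace. Its singular part, atoms included, is $\mu_{\rm sing}$.

\item The free Fisher information is finite if there are $\xi_j\in L^2(M)$ such that $(\tau\otimes\tau)(\partial_jq)=\tau(\xi_jq)$ for all $q$. Its value is then $\Phi=\sum_j\|\xi_j\|_2^2$.

\item A dual system is a family of bounded operators $D_j$ on $L^2(M)$ such that $D_j(yx_i)-D_j(y)x_i=\delta_{ij}\tau(y)1$ for all $y\in M$.
\end{enumerate}

Scalar products are linear in the first variable. The notions in (4) and (5) are those of \cite{vo}, with right multiplications used in (5).

\section{Commutators}

Both of our hypotheses will be used through a weak form of dual system.

\begin{definition}
A finite sum $\kappa=\sum g\otimes h\in M\otimes M$ is called $j$-admissible if there is a bounded linear map $D:M\to L^2(M)$ such that, for all $i$ and all $y\in M$:
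$$D(yx_i)-D(y)x_i=\delta_{ij}\sum\tau(yg)h$$
\end{definition}

By induction on the degree, for $q\in\mathcal R$ with $\partial_jq=\sum a\otimes b$ we have:
\begin{equation}\label{comm}
D(yq)-D(y)q=\sum\tau(yag)hb
\end{equation}

The sum is over the terms of both $\kappa$ and $\partial_jq$.

\begin{proposition}
If $\Phi<\infty$ then $1\otimes1$ is $j$-admissible for any $j$, with $\|D\|\leq2\sqrt\Phi$.
\end{proposition}

\begin{proof}
The $x_j$ satisfy no algebraic relation \cite{msw}, so we can set $D(q)=(\tau\otimes{\rm id})(\partial_jq)$. The required identity holds when $y$ is a polynomial, by the Leibniz rule. Dabrowski's inequality \cite[Lemma 12]{da} states that:
$$\|(\tau\otimes{\rm id})(\partial_jq)\|_2\leq2\|\xi_j\|_2\|q\|$$

Thus $D$ extends to $C=C^*(1,x_1,\ldots,x_n)$, and then to a map $C^{**}\to L^2(M)$ of the same norm, continuous from the weak$^*$ topology to the weak topology. The identity persists by continuity. Since $M$ is a direct summand of $C^{**}$, on which the normal extension of $\tau$ restricts to $\tau$, we can restrict $D$ to $M$.
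\end{proof}

\begin{proposition}
If $x_1,\ldots,x_n$ are free, the following are $j$-admissible, with $D$ bounded on $L^2(M)$.
\begin{enumerate}
\item $x_j\otimes1-1\otimes x_j$.
\item $g\otimes g$, where $g=1_B(x_j)$, and $B$ is a Borel set on which $\mu_j$ is absolutely continuous with bounded density.
\end{enumerate}
\end{proposition}

\begin{proof}
The space $L^2(M)$ is the free product of the pointed spaces $H_i=L^2(\mu_i)$, see \cite{vdn}. Given $S\in B(H_j)$, let $D$ be its left action on this free product. Right multiplication by $x_i$ is the right action of $x_i\in B(H_i)$. These two actions commute, except when $i=j$, on the subspace $H_j$. So, with $E_j$ being the projection onto $H_j$:
$$D(yx_i)-D(y)x_i=\delta_{ij}(Sx_j-x_jS)E_jy$$

For (1) we take $Sf=\tau(f)1$. For (2) we take:
$$(Sf)(x)=1_B(x)\ {\rm p.v.}\!\int_B\frac{f(y)}{y-x}\,d\mu_j(y)$$

This is bounded on $L^2(\mu_j)$, because the density is bounded on $B$ and the Hilbert transform is bounded on $L^2(\mathbb R)$. We have $(Sx_j-x_jS)f=\tau(fg)g$, as required.
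\end{proof}

In particular, free variables with bounded densities have a dual system.

\section{Critical values}

We fix a self-adjoint matrix $P=(P_{lk})\in M_N(\mathcal R)$, of degree at most $d\geq1$.

A configuration consists of bounded self-adjoint operators $Y_1,\ldots,Y_n$ on a Hilbert space $H$, and of a unit vector $\psi=(\psi_1,\ldots,\psi_N)\in H^N$. We let $V_r\subset H$ be the span of the vectors $q(Y)\psi_k$ with $\deg q\leq r$, and we set:
$$F(Y,\psi)=\langle P(Y)\psi,\psi\rangle$$

\begin{definition}
The $j$-th gradient of a configuration is the finite rank operator
$$\nabla_j\eta=\sum_{k,l}\sum\langle a(Y)\eta,\psi_l\rangle\,b(Y)\psi_k$$
where the inner sum is over the terms of $\partial_jP_{lk}=\sum a\otimes b$.
\end{definition}

The derivative of $F$ with respect to $Y_j$, in a self-adjoint direction $Z$, is ${\rm Tr}(Z\nabla_j)$. Since $F$ is real, $\nabla_j$ is self-adjoint. Its range lies in $V_{d-1}$.

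\begin{definition}
For a finite set $S\subset\mathbb R$, we let $\Sigma(P,S)$ be the set of numbers $t$ for which some configuration satisfies, for all $j$:
$$P(Y)\psi=t\psi,\qquad[Y_j,\nabla_j]=0,\qquad\prod_{\lambda\in S}(Y_j-\lambda)\nabla_j=0$$
For $S=\emptyset$ the last condition reads $\nabla_j=0$, and we write $\Sigma(P)=\Sigma(P,\emptyset)$.
\end{definition}

\begin{theorem}
The set $\Sigma(P,S)$ is finite.
\end{theorem}

\begin{proof}
{\bf Step 1.} We reduce to finite dimensions. Let $Y_j'$ be the compression of $Y_j$ to $V_d$. By induction on the degree, $q(Y')\psi_k=q(Y)\psi_k$ for $\deg q\leq d$. So $P(Y')\psi=t\psi$, and the new gradients are the restrictions of the old ones to $V_d$.

The range of $\nabla_j$ is invariant under $Y_j$ and lies in $V_d$, so $Y_j'=Y_j$ on this range. Thus the other two conditions are preserved as well. We can therefore assume that $H=\mathbb C^m$, with $m\leq N(1+n+\ldots+n^d)$.

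{\bf Step 2.} For fixed $m$, the configurations satisfying the three conditions, with $t=F(Y,\psi)$, form a real algebraic set. Such a set is a finite union of connected smooth submanifolds \cite[Section 2.9]{bcr}. So it is enough to prove that $F$ is constant along any smooth path in this set. We have:
$$\dot F=\sum_j{\rm Tr}(\dot Y_j\nabla_j)+2\,{\rm Re}\langle P(Y)\psi,\dot\psi\rangle$$

The last term vanishes, because $P(Y)\psi=t\psi$ and $\|\psi\|=1$. This settles the case $S=\emptyset$.

Otherwise let $\ell_\lambda$, $\lambda\in S$, be the Lagrange interpolation polynomials for $S$. We fix $j$ and we set $T_\lambda=\ell_\lambda(Y_j)\nabla_j$. These operators are self-adjoint, they sum up to $\nabla_j$, and $(Y_j-\lambda)T_\lambda=0$. By differentiating we get:
$$\dot Y_jT_\lambda+(Y_j-\lambda)\dot T_\lambda=0$$

At a given point of the path, let $Q$ be the projection onto $\ker(Y_j-\lambda)$. Multiplying on the left by $Q$ gives $Q\dot Y_jT_\lambda=0$. Since $T_\lambda Q=T_\lambda$, we obtain ${\rm Tr}(\dot Y_jT_\lambda)=0$. Summing over $\lambda$ and $j$ gives $\dot F=0$.
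\end{proof}

\section{Twisting by roots of unity}

We relate now the gradients to the law $\mu$ of $P$. Let $C\subset M$ be a separable unital $C^*$-subalgebra containing the $x_j$.

The GNS representation of a state $\phi$ on $M_N(C)$ is the amplification of a representation $\sigma:C\to B(H)$. With $\psi\in H^N$ being the cyclic vector and $Y_j=\sigma(x_j)$, we get a configuration. The vectors $\sigma(a)\psi_k$ are total in $H$. We write:
$$\phi_{lk}(a)=\phi(E_{lk}\otimes a)=\langle\sigma(a)\psi_k,\psi_l\rangle$$

Fix a $j$-admissible element $\kappa=\sum g\otimes h\in C\otimes C$, two elements $u,v\in C$, and two indices $\alpha,\beta\leq N$. We consider the following function:
\begin{eqnarray*}
\Theta(\phi)
&=&\sum\langle\sigma(vh)\nabla_j\sigma(gu)\psi_\alpha,\psi_\beta\rangle\\
&=&\sum_{k,l}\sum\phi_{l\alpha}(agu)\,\phi_{\beta k}(vhb)
\end{eqnarray*}

Here $\partial_jP_{lk}=\sum a\otimes b$. The second formula shows that $\Theta$ is weak$^*$ continuous.

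For an interval $I$, let $e_I$ be the corresponding spectral projection of $P$. If $\mu(I)>0$ we have a state on $M_N(C)$, given by:
$$\phi_I(T)=\frac{({\rm tr}\otimes\tau)(e_IT)}{\mu(I)}$$

Our main estimate is as follows.

\begin{theorem}
There is a constant $K$ such that, for any disjoint intervals $I_1,\ldots,I_s$ having positive mass and length at most $\varepsilon$:
$$\sum_{k=1}^s\mu(I_k)^3|\Theta(\phi_{I_k})|^2\leq K\varepsilon^2$$
If the map $D$ associated to $\kappa$ is bounded on $L^2(M)$, then we also have $\mu(I)|\Theta(\phi_I)|\leq K|I|$, for any interval $I$ of positive mass.
\end{theorem}

\begin{proof}
We use the following bilinear form on $M_N(M)$:
$$B(y,z)=\sum_k\tau(D(uy_{\alpha k})z_{k\beta}v)$$

It satisfies $|B(y,z)|\leq K_0\|y\|\,\|z\|_2$ for some $K_0$. By (\ref{comm}), for any $t\in\mathbb R$:
$$B(y(P-t),z)-B(y,(P-t)z)=\sum_{k,l}\sum\tau(y_{\alpha l}agu)\,\tau(z_{k\beta}vhb)$$

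We have $\tau((e_I)_{kl}a)=N\mu(I)(\phi_I)_{lk}(a)$. So with $y=z=e_I$ we get:
\begin{equation}\label{loc}
N^2\mu(I)^2\Theta(\phi_I)=B((P-t)e_I,e_I)-B(e_I,(P-t)e_I)
\end{equation}

If $D$ is bounded on $L^2(M)$ then $|B(y,z)|\leq K_1\|y\|_2\|z\|_2$. With $t\in I$ the right side of (\ref{loc}) is then at most $2K_1|I|\mu(I)$, and this gives the second assertion.

In general, we write $e_k=e_{I_k}$ and $\Theta_k=\Theta(\phi_{I_k})$, and we pick $t_k\in I_k$. With $w=e^{2\pi i/s}$, consider the following commuting elements:
$$U=\sum_kw^ke_k,\qquad T=\sum_k(P-t_k)e_k,\qquad Z=\sum_k\mu(I_k)\overline{\Theta}_ke_k$$

Let $A$ be the sum in the statement. We have $\|U\|\leq1$, $\|T\|\leq\varepsilon$ and $\|Z\|_2=\sqrt A$. The average of $w^{r(k-l)}$ over $r=1,\ldots,s$ is $\delta_{kl}$, so (\ref{loc}) gives:
$$N^2A=\frac1s\sum_{r=1}^s\Big(B(U^rT,U^{*r}Z)-B(U^r,U^{*r}TZ)\Big)$$

Each term is bounded by $2K_0\varepsilon\sqrt A$. Thus $A\leq4K_0^2\varepsilon^2$.
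\end{proof}

We let now the intervals shrink. Denote by $I_r(t)$ the half-open dyadic interval of length $2^{-r}$ which contains $t$. For $T\in M_N(C)$, the functions $t\mapsto\phi_{I_r(t)}(T)$ form a bounded martingale with respect to $\mu$. Since $C$ is separable, for $\mu$-almost every $t$ the states $\phi_{I_r(t)}$ converge to a state $\phi_t$. For $f$ bounded and Borel we have:
\begin{equation}\label{dis}
({\rm tr}\otimes\tau)(f(P)T)=\int f(t)\phi_t(T)\,d\mu(t)
\end{equation}

The configuration of $\phi_t$ will be called the fiber at $t$. Since $\phi_t((P-t)^2)=0$, it satisfies $P(Y)\psi=t\psi$.

\begin{theorem}
If $\sum g\otimes h\in C\otimes C$ is $j$-admissible, then for $\mu_{\rm sing}$-almost every $t$, the fiber at $t$ satisfies:
$$\sum\sigma(h)\nabla_j\sigma(g)=0$$
\end{theorem}

\begin{proof}
Theorem 3.1, applied to the dyadic intervals of length $2^{-r}$, gives:
$$\int\big(2^r\mu(I_r(t))\big)^2\,|\Theta(\phi_{I_r(t)})|^2\,d\mu(t)\leq K$$

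By the differentiation theorem for measures, $2^r\mu(I_r(t))\to\infty$ for $\mu_{\rm sing}$-almost every $t$. Fatou's lemma then gives $\Theta(\phi_t)=0$ for $\mu_{\rm sing}$-almost every $t$. We conclude by letting $\alpha,\beta$ vary, and $u,v$ run over a countable dense subset of $C$.
\end{proof}

\section{Fisher information}

When $1\otimes1$ is admissible, a compactness argument makes Theorem 3.2 quantitative.

\begin{theorem}
Let $P\in M_N(\mathcal R)$ be self-adjoint.
\begin{enumerate}
\item If $\Phi<\infty$, then outside the finite set $\Sigma(P)$ the law of $P$ is absolutely continuous, with density locally in $L^3$.
\item If there is a dual system, then outside $\Sigma(P)$ the law of $P$ is absolutely continuous, with locally bounded density.
\end{enumerate}
\end{theorem}

\begin{proof}
In both cases $1\otimes1$ is $j$-admissible for any $j$. Let $Q(\phi)$ be the sum of the corresponding numbers $|\Theta(\phi)|^2$, over all $j,\alpha,\beta$ and all monomials $u,v$ of degree at most $d-1$. Each $\nabla_j$ is self-adjoint with range in $V_{d-1}$, so $Q(\phi)=0$ implies $\nabla_j=0$ for all $j$.

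Let $L$ be a compact interval disjoint from $\Sigma(P)$. We claim that there is $c>0$ such that $Q(\phi_I)\geq c$, for any short enough interval $I$ of positive mass which meets $L$.

Indeed, otherwise we can find intervals $I_i$ and points $t_i\in I_i\cap L$, with $|I_i|\to0$ and $Q(\phi_{I_i})\to0$. We can assume $t_i\to t\in L$ and $\phi_{I_i}\to\phi$. Then $\phi((P-t)^2)=0$ and $Q(\phi)=0$. This gives $t\in\Sigma(P)$, a contradiction.

In case (2), Theorem 3.1 gives now $\mu(I)\leq K'|I|$ for such intervals, and we are done. In case (1) it gives $\sum\mu(I)^3\leq K'\varepsilon^2$, where the sum is over the dyadic intervals of small length $\varepsilon$ which meet $L$. For $f$ continuous and supported in $L$, the H\"older inequality gives:
$$\int|f|\,d\mu\leq\Big(\sum\frac{\mu(I)^3}{\varepsilon^2}\Big)^{1/3}\Big(\sum\varepsilon\sup_I|f|^{3/2}\Big)^{2/3}$$

With $\varepsilon\to0$ we get $\int|f|\,d\mu\leq K''\|f\|_{L^{3/2}(\mathbb R)}$. By duality, $\mu$ has a density in $L^3$ on the interior of $L$.
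\end{proof}

\section{H\"older exponents}

It remains to control $\mu$ near the points of $\Sigma(P)$. For scalar polynomials, this is done by the following free analogue of the Carbery--Wright inequality \cite{cw}. For $q\in\mathcal R$ and $\varepsilon>0$ we set:
$$\delta(q,\varepsilon)=\tau\big(1_{[0,\varepsilon]}(|q|)\big)$$

\begin{theorem}
Let $q\in\mathcal R$ have degree $d\geq1$, and let $c\neq0$ be the coefficient of one of its monomials of degree $d$.
\begin{enumerate}
\item If $\Phi<\infty$ then $\delta(q,\varepsilon)\leq(12d)^{2/3}\Phi^{1/3}(\varepsilon/|c|)^{2/(3d)}$.
\item If $(D_j)$ is a dual system then $\delta(q,\varepsilon)\leq4d\max_j\|D_j\|\,(\varepsilon/|c|)^{1/d}$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Let $D_j$ be the maps in Proposition 1.2, of norm at most $\Lambda=2\sqrt\Phi$. We can assume that $\theta=\delta(q,\varepsilon)$ is positive, and we set:
$$K=6d\Lambda\theta^{-3/2},\qquad\varepsilon_i=K^i\varepsilon$$

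Let $m_i$ be the chosen monomial, with its first $i$ letters deleted. We construct polynomials $q_0=q,q_1,\ldots,q_d$, such that $q_i$ has degree $d-i$, has coefficient $c$ at $m_i$, and satisfies:
$$\delta(q_i,\varepsilon_i)\geq\theta-\frac{i\theta}{2d}$$

Assume that $q_i$ is constructed, with $i<d$. Let $e,f$ be the spectral projections of $|q_i|,|q_i^*|$ on $[0,\varepsilon_i]$. They have the same trace $\delta\geq\theta/2$. Let $X_j$ be the first letter of $m_i$, write $\partial_jq_i=\sum a\otimes b$, and set:
$$q_{i+1}=\frac1\delta\sum\tau(fa)\,b$$

The terms of top degree come from $a=1$, so the degree and the coefficient are as required. By (\ref{comm}) we have $\delta q_{i+1}=D_j(fq_i)-D_j(f)q_i$, hence:
$$\delta\|q_{i+1}e\|_1\leq\|D_j(fq_i)\|_2\|e\|_2+\|D_j(f)\|_2\|q_ie\|_2\leq2\Lambda\varepsilon_i\sqrt\delta$$

This gives $\|q_{i+1}e\|_1\leq3\Lambda\varepsilon_i\theta^{-1/2}=\varepsilon_{i+1}\theta/(2d)$. So the spectral projection of $|q_{i+1}e|$ on $(\varepsilon_{i+1},\infty)$ has trace at most $\theta/(2d)$. By removing it from $e$ we get a projection $e'$, with:
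$$\tau(e')\geq\delta-\frac\theta{2d},\qquad\|q_{i+1}e'\|\leq\varepsilon_{i+1}$$

The range of $e'$ meets trivially the spectral subspace of $|q_{i+1}|$ on $(\varepsilon_{i+1},\infty)$. Thus $\delta(q_{i+1},\varepsilon_{i+1})\geq\tau(e')$, and the construction is complete.

At the end we have $q_d=c$ and $\delta(c,\varepsilon_d)>0$. So $|c|\leq K^d\varepsilon$, which is the inequality in the statement.

(2) With $\Lambda=\max_j\|D_j\|$ we have $\|D_j(fq_i)\|_2\leq\Lambda\varepsilon_i\sqrt\delta$ and $\|D_j(f)\|_2\leq\Lambda\sqrt\delta$. Thus $\|q_{i+1}e\|_1\leq2\Lambda\varepsilon_i$, and the same proof works with $K=4d\Lambda/\theta$.
\end{proof}

\begin{theorem}
Assume $\Phi<\infty$, and let $p\in\mathcal R$ be self-adjoint, of degree $d\geq1$. Then the law of $p$ is absolutely continuous. Its distribution function is H\"older continuous of exponent $2/(3d)$, and of exponent $1/d$ if there is a dual system.
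\end{theorem}

\begin{proof}
The H\"older bounds follow from Theorem 5.1 with $q=p-t$, because $c$ does not depend on $t$. In particular the finite set $\Sigma(p)$ has no mass, and Theorem 4.1 gives the first assertion.
\end{proof}

\section{Free variables}

From now on $x_1,\ldots,x_n$ are free, with no assumption on the Fisher information. The gradients need no longer vanish on the singular part. However, Proposition 1.3 (1) and Theorem 3.2 show that for $\mu_{\rm sing}$-almost every $t$, and for all $j$:
\begin{equation}\label{lib}
[Y_j,\nabla_j]=0
\end{equation}

So the range of $\nabla_j$ has a basis of joint eigenvectors of $Y_j$ and $\nabla_j$.

\begin{theorem}
Assume that $x_1,\ldots,x_n$ are free, and that no $\mu_j$ has a singular continuous part. Then for any self-adjoint $P\in M_N(\mathcal R)$, the law of $P$ has no singular continuous part.
\end{theorem}

\begin{proof}
Let $B_{jr}$ be the set of points which are not atoms of $\mu_j$, and where the density of its absolutely continuous part is at most $r$. Set $g_{jr}=1_{B_{jr}}(x_j)$. Let $f_{jr}$ be the sum of $g_{jr}$ and of the spectral projections of $x_j$ at its first $r$ atoms, in some enumeration. By our assumption, the projections $f_{jr}$ increase to $1$ as $r\to\infty$.

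We take $C$ to be generated by $1$, the $x_j$, the $g_{jr}$ and the projections at the atoms. For $T\in M_N(C)$, formula (\ref{dis}) gives:
$$\int\phi_t(T^*(1-f_{jr})T)\,d\mu(t)\to0$$

The integrand decreases with $r$. By letting $T$ run over a countable dense set, we get $\sigma(f_{jr})\to1$ strongly, in $\mu$-almost every fiber.

By Proposition 1.3 (2) and Theorem 3.2, in $\mu_{\rm sing}$-almost every fiber we have in addition (\ref{lib}), and $\sigma(g_{jr})\nabla_j\sigma(g_{jr})=0$ for all $j,r$. Fix such a fiber, at $t$.

Let $\eta$ be a unit vector with $\nabla_j\eta=\nu\eta$, $\nu\neq0$, and $Y_j\eta=\lambda\eta$. Assume that $\lambda$ is not an atom of $\mu_j$. The image under $\sigma$ of the projection at an atom $\lambda'$ has range in $\ker(Y_j-\lambda')$, so it kills $\eta$. Thus $\sigma(g_{jr})\eta=\sigma(f_{jr})\eta\to\eta$, and we get a contradiction:
$$\nu=\lim_{r\to\infty}\langle\sigma(g_{jr})\nabla_j\sigma(g_{jr})\eta,\eta\rangle=0$$

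So all the eigenvalues of $Y_j$ on the range of $\nabla_j$ are atoms of $\mu_j$. This means that $t\in\Sigma(P,S)$, for some finite set $S$ consisting of atoms of $\mu_1,\ldots,\mu_n$. There are countably many such sets $S$. By Theorem 2.3, the measure $\mu_{\rm sing}$ is carried by a countable set.
\end{proof}

\section{Relations in the fibers}

If $\mu_j$ has a singular continuous part, the eigenvalues of $Y_j$ can no longer be confined to a countable set. For scalar polynomials we will exclude the eigenvectors altogether, by finding the relations of low degree satisfied by $\psi$.

In this section the $x_j$ are free and nonatomic. By \cite{ss}, any nonzero element of $\mathcal R$ is then injective as an operator, and so is its adjoint. In particular, nonconstant self-adjoint polynomials have no atoms.

We fix a self-adjoint $p\in\mathcal R$ of degree $d\geq1$, with law $\mu$, and we let $W\subset\mathcal R$ be the space of polynomials of degree at most $d$. The fiber at $t$ produces a proper left ideal, which contains $p-t$:
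$$J_t=\{q\in\mathcal R\mid q(Y)\psi=0\}=\{q\in\mathcal R\mid\phi_t(q^*q)=0\}$$

For $u\in M$ and $\partial_jq=\sum a\otimes b$ we write $u\partial_jq=\sum ua\otimes b\in M\otimes\mathcal R$. Our first lemma is a form of the standard division algorithm for left ideals \cite{co}.

\begin{lemma}
For any proper left ideal $J\subset\mathcal R$ there are nonconstant elements $g_1,\ldots,g_r\in J\cap W$ with the following properties.
\begin{enumerate}
\item $J\cap W\subset\mathcal Rg_1+\ldots+\mathcal Rg_r$.
\item If $u_i\in M$ satisfy $\sum_iu_i\partial_jg_i\in M\otimes J$ for all $j$, then $u_i=0$ for all $i$.
\end{enumerate}
\end{lemma}

\begin{proof}
We order the monomials by degree, then lexicographically. Call a monomial standard if it is not the leading monomial of an element of $J$. The standard monomials form a basis of $\mathcal R/J$, containing $1$. Modulo $J$, any monomial is a combination of standard monomials which do not exceed it.

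Let $m_1,\ldots,m_r$ be the nonstandard monomials of degree at most $d$ which become standard when their first letter is deleted. Pick $g_i\in J$ with leading term $m_i$. Any nonstandard monomial of degree at most $d$ ends with some $m_i$, so (1) follows by successively cancelling leading terms.

For (2), assume that some $u_i$ is nonzero, and choose $i$ with this property such that $m_i$ is largest. Write $m_i=X_jb_0$, with $b_0$ standard. Consider a term $a\otimes b$ of $\partial_jg_l$, where $u_l\neq0$. We have $aX_jb\leq m_i$, so $b\leq b_0$. Equality holds only for the term $1\otimes b_0$ coming from the leading term of $g_i$.

Thus in $M\otimes(\mathcal R/J)$, the coefficient of $b_0$ in $\sum_lu_l\partial_jg_l$ is $u_i\neq0$. This is a contradiction.
\end{proof}

\begin{lemma}
For $\mu$-almost every $t$, and for any $q\in J_t\cap W$, there are $u,v\in M$ with $u\neq0$ such that, for all $j$:
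$$u\partial_jq-v\partial_jp\in M\otimes J_t$$
\end{lemma}

\begin{proof}
{\bf Step 1.} Let $q_1,\ldots,q_m$ be a basis of $W$. Given bounded Borel functions $c_1,\ldots,c_m$, we set $q^t=\sum_kc_k(t)q_k$. By (\ref{dis}) we have:
$$\Big\|\sum_kq_kc_k(p)\Big\|_2^2=\int\phi_t((q^t)^*q^t)\,d\mu(t)$$

So $\sum_kq_kc_k(p)=0$ if and only if $q^t\in J_t$ for almost every $t$.

{\bf Step 2.} Since $\mu$ has no atoms, it is enough to work on an interval $I=(t_0-\varepsilon,t_0+\varepsilon)$ such that the spectral projection $e$ of $p$ on $[t_0-2\varepsilon,t_0+2\varepsilon]$ has trace less than $1/m$.

The range projections of the elements $q_ke$ have trace at most $\tau(e)$. So there is a nonzero projection $u$ with $uq_ke=0$ for all $k$. For $r\geq0$ we set:
$$v_{kr}=uq_k(1-e)(p-t_0)^{-r-1}$$

The inverse is taken on the range of $1-e$, so that $\|v_{kr}\|=O((2\varepsilon)^{-r})$. We have $v_{k0}(p-t_0)=uq_k$, and $v_{kr}(p-t_0)=v_{k,r-1}$ for $r\geq1$.

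{\bf Step 3.} Fix $j$, and let $D$ be the map in Proposition 1.3 (1). For $y\in M$ and $q\in W$, formula (\ref{comm}) says that $D(yq)-D(y)q$ is the value at $x$ of the following element of $W$:
$$L(y,q)=\sum\big(\tau(yax_j)\,b-\tau(ya)\,X_jb\big)$$

Assume that the $c_k$ vanish outside $I$, and that $q^t\in J_t$ almost everywhere. Let $z$ be a monomial. By Step 1 we have:
$$\sum_kL(zu,q_k)c_k(p)=\sum_kD(zuq_k)c_k(p)$$

On the other hand $L(y,p)=L(y,p-t_0)$, so the following series telescopes:
$$\sum_{r\geq0}L(zv_{kr},p)(p-t_0)^rc_k(p)=D(zuq_k)c_k(p)$$

Indeed, its remainder is $D(zv_{kr})(p-t_0)^{r+1}c_k(p)$, whose $L^2$ norm is $O(2^{-r})$. We sum over $k$, we compare the two formulae, and we use Step 1 again. With $v^t=\sum_{k,r}c_k(t)(t-t_0)^rv_{kr}$, this gives for almost every $t\in I$:
$$L(zu,q^t)-L(zv^t,p)\in J_t$$

Now let $(c_k)$ run over the columns of the orthogonal projection onto the kernel of the matrix $(\phi_t(q_l^*q_k))_{lk}$, for $t\in I$. This projection is a Borel function of $t$, and the corresponding $q^t$ span $J_t\cap W$. So, for almost every $t\in I$ and any $q\in J_t\cap W$, there is $v\in M$ such that $L(zu,q)-L(zv,p)\in J_t$, for all $j$ and all monomials $z$.

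{\bf Step 4.} Let $\omega\in M\otimes H$ be the image of $u\partial_jq-v\partial_jp$ under the map $y\otimes b\mapsto y\otimes b(Y)\psi$. The functionals $\tau(z\,\cdot)$ separate the points of $M$, so the conclusion of Step 3 reads:
$$\omega(x_j\otimes1)=(1\otimes Y_j)\omega$$

Write $\omega=\sum y_i\otimes\eta_i$, with the $\eta_i$ linearly independent. The above equation shows that the span of the $y_i$ is invariant under right multiplication by $x_j$. This span is finite dimensional and $x_j$ has no eigenvalues, so it is zero. Thus $\omega=0$, which is the assertion.
\end{proof}

A nonconstant polynomial is called irreducible if it is not a product of two nonconstant polynomials.

\begin{proposition}
For $\mu$-almost every $t$ such that $p-t$ is irreducible, we have:
$$J_t\cap W=\mathbb C(p-t)$$
\end{proposition}

\begin{proof}
Take $t$ as in Lemma 7.2. Let $g_1,\ldots,g_r$ be given by Lemma 7.1 for $J_t$, and write $p-t=\sum_lh_lg_l$. Fix $i$, and let $u,v$ be associated to $q=g_i$. By the Leibniz rule we have $v\partial_jp=\sum_lvh_l\partial_jg_l$ modulo $M\otimes J_t$. So, for all $j$:
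$$(u-vh_i)\partial_jg_i-\sum_{l\neq i}vh_l\partial_jg_l\in M\otimes J_t$$

By Lemma 7.1 we get $u=vh_i$, and $vh_l=0$ for $l\neq i$. The first equality gives $v\neq0$. The second one then gives $h_l=0$ for $l\neq i$, since nonzero polynomials have dense range.

Thus $p-t=h_ig_i$, and by irreducibility $g_i$ is a scalar multiple of $p-t$. This holds for any $i$, so $J_t\cap W\subset\mathcal R(p-t)$. We conclude by comparing degrees.
\end{proof}

\section{Nonatomic variables}

We need two facts about the free algebra.
\begin{enumerate}
\item Bergman's centralizer theorem \cite{bg}: the centralizer of a nonconstant element of $\mathcal R$ is of the form $\mathbb C[h]$, with $h\in\mathcal R$.

\item Vol\v{c}i\v{c}'s free Bertini theorem \cite{vl}: if $p\in\mathcal R$ is nonconstant and $p-t$ is reducible for infinitely many scalars $t$, then $p$ is composite. That is, $p=f(h)$ with $h\in\mathcal R$ and with $f$ a polynomial in one variable, of degree at least $2$.
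\end{enumerate}

\begin{theorem}
Assume that $x_1,\ldots,x_n$ are free and nonatomic, and let $p\in\mathcal R$ be self-adjoint. If $p$ belongs to none of the algebras $\mathbb C[X_j]$, then its law is absolutely continuous.
\end{theorem}

\begin{proof}
We first reduce to the case where $p$ is not composite. Let $\mathbb C[h]$ be the centralizer of $p$. It is stable under the involution, so $h^*$ is an affine function of $h$. By replacing $h$ with $h+h^*$ or with $i(h-h^*)$, whichever is nonconstant, we can assume $h=h^*$. Then $p=f(h)$, with $f$ real and nonconstant.

If $h=g(h_1)$ then $h_1$ commutes with $p$, so $h_1\in\mathbb C[h]$, and $\deg g=1$. Thus $h$ is not composite. Also, $h$ belongs to no $\mathbb C[X_j]$. Since $f$ maps absolutely continuous measures to absolutely continuous measures, we can replace $p$ by $h$.

Now $p-t$ is irreducible for all but finitely many $t$. Assume that $\mu_{\rm sing}\neq0$. This measure has no atoms, so we can find $t\notin\Sigma(p)$ such that $p-t$ is irreducible, and such that both (\ref{lib}) and Proposition 7.3 hold at $t$.

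Since $t\notin\Sigma(p)$, some $\nabla_j$ is nonzero. By (\ref{lib}), its range contains an eigenvector of $Y_j$, say with eigenvalue $\lambda$. This vector is of the form $b(Y)\psi$, with $b\neq0$ and $\deg b\leq d-1$. So $(X_j-\lambda)b$ is a nonzero element of $J_t\cap W$, and for some scalar $c\neq0$ we have:
$$(X_j-\lambda)b=c(p-t)$$

By irreducibility $b$ is constant. Thus $p\in\mathbb C[X_j]$, a contradiction.
\end{proof}

\section{Examples}

We check here that the above statements cannot be improved. The exceptional set is easy to find in the homogeneous case.

\begin{proposition}
If $P$ is homogeneous of degree $d\geq1$ then $\Sigma(P)\subset\{0\}$.
\end{proposition}

\begin{proof}
Euler's identity gives $\sum_j{\rm Tr}(Y_j\nabla_j)=d\,F(Y,\psi)$.
\end{proof}

The free Bessel laws show that this set is really needed in Theorem 4.1. Let $x_1,\ldots,x_s$ be free standard semicircular variables, and let $\pi$ be the free Poisson law. We have:
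$${\rm law}\,(x_1\ldots x_sx_s\ldots x_1)=\pi^{\boxtimes s}$$

By \cite[Theorem 2.1]{bbcc}, the density is of order $t^{-s/(s+1)}$ at $0$. So it is not in $L^3$ near $0$, and there is no $r>1$ such that all polynomials have a density in $L^r$.

Regarding the exponents, recall from \cite{vo} that a variable with density in $L^3$ has finite Fisher information, and that this information is additive for free variables. The polynomial $p=X_1$ then shows that $L^3$ is optimal in Theorem 4.1.

Next, take free variables having density proportional to $|t|^{-\gamma}$ on $[-1,1]$, with $0\leq\gamma<1/3$. For $p=X_1^d$ and $\varepsilon\leq1$ we have:
$$\mu([-\varepsilon,\varepsilon])=\varepsilon^{(1-\gamma)/d}$$

With $\gamma\to1/3$ we see that the exponent $2/(3d)$ is optimal. At $\gamma=0$ there is a dual system, so the exponent $1/d$ is optimal as well.

Finally, $p=X_1$ shows that the assumption on the $\mu_j$ in Theorem 6.1 and the assumption on $p$ in Theorem 8.1 are both necessary. One case is not covered by these two theorems, namely that of free families having both atoms and singular continuous parts. There a polynomial in two variables can be singular continuous, as shown by $x_1+x_2^2-x_2$ with $x_1$ singular continuous and $x_2$ a projection. We do not have a classification of such polynomials.

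\begin{thebibliography}{99}

\bibitem{an}G.W. Anderson, Preservation of algebraicity in free probability, arXiv:1406.6664.

\bibitem{acsy}O. Arizmendi, G. C\'ebron, R. Speicher and S. Yin, Universality of free random variables: atoms for non-commutative rational functions, {\em Adv. Math.} {\bf 443} (2024), 109595.

\bibitem{bbcc}T. Banica, S.T. Belinschi, M. Capitaine and B. Collins, Free Bessel laws, {\em Canad. J. Math.} {\bf 63} (2011), 3--37.

\bibitem{bm}M. Banna and T. Mai, H\"older continuity of cumulative distribution functions for noncommutative polynomials under finite free Fisher information, {\em J. Funct. Anal.} {\bf 279} (2020), 108710.

\bibitem{be}S.T. Belinschi, The Lebesgue decomposition of the free additive convolution of two probability distributions, {\em Probab. Theory Related Fields} {\bf 142} (2008), 125--150.

\bibitem{bg}G.M. Bergman, Centralizers in free associative algebras, {\em Trans. Amer. Math. Soc.} {\bf 137} (1969), 327--344.

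\bibitem{bcr}J. Bochnak, M. Coste and M.-F. Roy, Real algebraic geometry, Springer (1998).

\bibitem{cw}A. Carbery and J. Wright, Distributional and $L^q$ norm inequalities for polynomials over convex bodies in $\mathbb R^n$, {\em Math. Res. Lett.} {\bf 8} (2001), 233--248.

\bibitem{cs}I. Charlesworth and D. Shlyakhtenko, Free entropy dimension and regularity of non-commutative polynomials, {\em J. Funct. Anal.} {\bf 271} (2016), 2274--2292.

\bibitem{co}P.M. Cohn, Free ideal rings and localization in general rings, Cambridge Univ. Press (2006).

\bibitem{da}Y. Dabrowski, A note about proving non-$\Gamma$ under a finite non-microstates free Fisher information assumption, {\em J. Funct. Anal.} {\bf 258} (2010), 3662--3674.

\bibitem{hm}J.W. Helton and S. McCullough, A Positivstellensatz for non-commutative polynomials, {\em Trans. Amer. Math. Soc.} {\bf 356} (2004), 3721--3737.

\bibitem{ji}H.C. Ji, Regularity properties of free multiplicative convolution on the positive line, {\em Int. Math. Res. Not.} (2021), 4522--4563.

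\bibitem{msw}T. Mai, R. Speicher and M. Weber, Absence of algebraic relations and of zero divisors under the assumption of full non-microstates free entropy dimension, {\em Adv. Math.} {\bf 304} (2017), 1080--1107.

\bibitem{mo}E. Mourre, Absence of singular continuous spectrum for certain self-adjoint operators, {\em Comm. Math. Phys.} {\bf 78} (1981), 391--408.

\bibitem{ss}D. Shlyakhtenko and P. Skoufranis, Freely independent random variables with non-atomic distributions, {\em Trans. Amer. Math. Soc.} {\bf 367} (2015), 6267--6291.

\bibitem{vo}D. Voiculescu, The analogues of entropy and of Fisher's information measure in free probability theory V: noncommutative Hilbert transforms, {\em Invent. Math.} {\bf 132} (1998), 189--227.

\bibitem{vdn}D. Voiculescu, K. Dykema and A. Nica, Free random variables, CRM Monograph Series {\bf 1}, Amer. Math. Soc. (1992).

\bibitem{vl}J. Vol\v{c}i\v{c}, Free Bertini's theorem and applications, {\em Proc. Amer. Math. Soc.} {\bf 148} (2020), 3661--3671.

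\end{thebibliography}

\end{document}
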